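\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PR}{\mathbb P}
\newcommand{\ES}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\1}[1]{\mathbf 1\{#1\}}

\begin{document}

\title[The lattice effect on percolation clusters]{The lattice effect for biased random walks on supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the biased random walk $X_n$ on the infinite cluster of supercritical bond percolation on $\Z^d$, $d\ge3$, when the bias has a rational direction. In the sub-ballistic regime the walk moves a distance $n^{\gamma+o(1)}$ in time $n$. We prove that, for all but finitely many values of the bias, $X_n/n^\gamma$ does not converge in law and the hitting times have no non-degenerate limit law under any normalization. The anomalous fluctuations of the ballistic regime fail to converge in the same way. The proof shows that a Fourier coefficient of the log-periodic tail of the regeneration times is a quasi-analytic function of the bias, and that it does not vanish at large bias. It uses electrical networks with complex conductances and a regeneration estimate which is uniform in the bias.
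\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Consider bond percolation on $\Z^d$, $d\ge3$, with parameter $p\in(p_c,1)$. We write $\bP$ for its law, $K_\infty$ for the infinite cluster and $\theta_p=\bP[0\in K_\infty]$. Fix $\ell\in\Z^d$ whose coordinates have greatest common divisor $1$, for instance $\ell=e_1$. The \emph{level} of a site is $V(x)=\ell\cdot x$, and that of an edge $e=\{x,y\}$ is $V(e)=(V(x)+V(y))/2$.

For $\beta>1$, give each open edge the conductance $c(e)=\beta^{V(e)}$, and let $P^\omega_x$ be the law of the corresponding reversible walk $(X_n)$ started at $x$. This is the model of \cite{Sz,FH}, with bias vector $\frac12(\log\beta)\ell$. We put $P=\bP\times P_0^\omega$ and $\PR=P[\,\cdot\mid 0\in K_\infty]$. Let
\[
\Delta_n=\inf\{t\ge0:V(X_t)\ge n\}.
\]

The walk is transient in direction $\ell$ and has a deterministic velocity $v$, see \cite{Sz} and also \cite{BGP}. Fribergh and Hammond \cite{FH} found a constant $\zeta=\zeta(d,p,\ell)\in(0,\infty)$ such that the exponent
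\[
\gamma=\frac{\zeta}{\log\beta}
\]
separates three regimes. If $\gamma<1$, then $v=0$, $V(X_n)=n^{\gamma+o(1)}$ and $\Delta_n=n^{1/\gamma+o(1)}$. If $\gamma>1$, then $v\ne0$, and a central limit theorem holds when $\gamma>2$. For $1<\gamma<2$ the fluctuations have size $n^{1/\gamma+o(1)}$, by Bowditch and Croydon \cite{BC}. We address the existence of limit laws when $\gamma<2$.

\begin{theorem}\label{main}
There is a finite set $\mathcal X=\mathcal X(d,p,\ell)$ such that the following holds under $\PR$ for every $\beta\notin\mathcal X$ with $\gamma<2$.

(i) There are no sequences $a_n\in\R$ and $a_n'>0$ for which $(\Delta_n-a_n)/a'_n$ converges in law to a non-degenerate limit.

(ii) If $\gamma<1$, then $X_n/n^\gamma$ is tight but does not converge in law.

(iii) If $1<\gamma<2$, then $(X_n-nv)/n^{1/\gamma}$ is tight but does not converge in law.
\end{theorem}

The obstruction lies in the tail of the regeneration times $\tau_1<\tau_2<\cdots$, which are defined in Section~\ref{walk}.

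\begin{theorem}\label{tail}
For every $\beta>1$ there is a positive continuous function $\kappa_\beta$ of period $1$ such that
\begin{equation}\label{taileq}
\PR[\tau_2-\tau_1>t]=t^{-\gamma}\bigl(\kappa_\beta(\log_\beta t)+o(1)\bigr)\qquad\text{as }t\to\infty.
\end{equation}
The set of $\beta$ for which $\kappa_\beta$ is constant is bounded and has no accumulation point in $(1,\infty)$.
\end{theorem}

The main point is the last sentence, since \eqref{taileq} alone is compatible with a stable limit law. To prove it we follow one Fourier coefficient as the bias varies. Write $b=\log\beta$ and $\mu=\ES[V(X_{\tau_2}-X_{\tau_1})]$, and set
\[
f(b)=\frac{\theta_p}{\mu}\int_0^1\kappa_\beta(s)e^{4\pi is}\,ds .
\]

\begin{theorem}\label{qa}
(i) The function $f$ is smooth on $(0,\infty)$. On every compact interval, $|f^{(j)}|\le(Cj\log j)^j$ for some $C$ and all $j\ge2$.

(ii) We have
\[
\lim_{\beta\to\infty}\frac{\int_0^1\kappa_\beta(s)e^{4\pi is}\,ds}{\int_0^1\kappa_\beta(s)\,ds}=\frac{\zeta}{\zeta+4\pi i}.
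\]
\end{theorem}

\begin{remark}
We do not know whether the exceptional set $\mathcal X$ can always be taken empty. Irrational directions are not treated here. Neither is the case $d=2$, where traps have a different geometry.
\end{remark}

Let us explain where the difficulty lies. A trap of depth $k$ occurs with probability of order $e^{-\zeta k}$, and it holds the walk for a time $\beta^kY$. Since $k$ is an integer, the tail of $\beta^k$ oscillates on the logarithmic scale. The random factor $Y$ damps this oscillation, and would remove it if $E[Y^{(\zeta+2\pi ij)/b}]$ vanished for all integers $j\neq0$. Now $Y$ involves an effective resistance in the percolation cluster, sampled at the traps which the walk happens to enter. Its law is not explicit and depends on $\beta$.

We now discuss earlier work. The lattice effect was discovered by Ben Arous, Fribergh, Gantert and Hammond \cite{BFGH} on Galton-Watson trees with leaves. They proved non-convergence for large bias, and named the walk on a percolation cluster as the problem behind their study. Gantert and Klenke \cite{GK} computed the oscillation for a single linear trap of geometric length. Stable limits do arise for randomly biased walks on trees \cite{H} and among heavy-tailed conductances \cite{FK}. The prediction that the lattice effect persists on percolation clusters for rational directions is discussed in \cite[Section 1.10]{H}, in the introduction of \cite{FH} and in \cite{BF}. Theorem~\ref{main} confirms it for $d\ge3$, up to finitely many biases.

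We use one recent result, the theorem of Fribergh and Hammond \cite{FH2} that long finite clusters have many renewal points (see also \cite{AK}). It is quoted as Theorem~\ref{massgap}. Our regeneration times are a variant of those of Sznitman \cite{Sz}. For fixed $\beta$, the exit estimate of Proposition~\ref{exit} is essentially the dynamic renormalization theorem of \cite{FH}. We give a different proof because we need constants which do not depend on $\beta$. The renewal equation of Section~\ref{bottom} follows an idea of Goldie \cite{Go}, and the conjugation in Section~\ref{complex} is in the spirit of Combes and Thomas \cite{CT}.

The paper is arranged as follows. Sections~\ref{trap} and \ref{walk} decompose the traps and the walk, and Section~\ref{sketch} outlines the rest of the argument. Sections~\ref{bottom}--\ref{periodic} prove \eqref{taileq} and approximate $\kappa_\beta$ by finite-volume quantities. Section~\ref{complex} continues these quantities to complex $\beta$. The theorems are proved in Section~\ref{limit}.

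We end with some conventions. By symmetry we assume $\ell_1\ge\dots\ge\ell_d\ge0$, and we put
\[
\sigma=\ell_1,\qquad S_j=\{x:j\le V(x)<j+\sigma\},\qquad \|x\|=\max_{i\ge2}|x_i|.
\]
A line parallel to $e_1$ meets $S_j$ exactly once, and a path coming from $\{V<j\}$ enters $\{V\ge j\}$ in $S_j$. We call $\|x-y\|$ the lateral distance. We fix an arbitrary $b_0>0$ and assume $b\ge b_0$. Up to the end of Section~\ref{periodic}, the constants $c,C$ and the symbols $O,o$ may depend on $d,p,\ell,b_0$, but they are \emph{uniform in $b\ge b_0$}.

\section{Decomposing a trap}\label{trap}

Nothing in this section depends on $\beta$. Let $\cC_a(x)$ be the open cluster of $x$ in the half-space $\{V\ge a\}$. For $x\in K_\infty$, define the \emph{top} and the \emph{depth} of $x$ by
\[
T(x)=\sup\{a\in\Z:\cC_a(x)\text{ is infinite}\},\qquad D(x)=V(x)-T(x),
\]
and put $D=0$ outside $K_\infty$. Up to a constant factor, $D$ is the backtrack function of \cite{FH}. Note that $T$ is constant on every finite cluster $\cC_a(x)\subset K_\infty$.

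The first lemma says that finite clusters are thin. It uses a block argument of the type in \cite{KZ}.

\begin{lemma}\label{thin}
There is $a_0\in\N$ such that, for $-\infty\le a\le-a_0$ and $t\ge1$,
\[
\bP\Bigl[\cC_a(0)\text{ is finite},\ \sum_{j\in\Z}|\cC_{a+a_0}(0)\cap S_j|^{1/2}\ge t\Bigr]\le Ce^{-ct}.
\]
\end{lemma}

\begin{proof}
For a large integer $R$, let $Q_z=Rz+[0,R)^d$ and $Q_z^+=Rz+[-3R,4R)^d$. Call $z\in\Z^d$ bad if some open path in $Q_z^+$ of sup-norm diameter at least $R$ is not joined to $Q_z$ inside $Q_z^+$. These events have a bounded range of dependence, and their probability tends to $0$ as $R\to\infty$, see \cite[Section 7.4]{Gr}. Put $a_0=4dR\sigma$. The set $\mathbb G=\{z:Q_z^+\subset\{V\ge a\}\}$ is $\Z^d$ or a half-space $\{V\ge a'\}$, and its blocks cover $\{V\ge a+a_0\}$.

We may assume that $\cC_a(0)$ is finite with diameter at least $2R$. Let $Z$ be the component of $0$ in $\{z\in\mathbb G:Q_z\text{ meets }\cC_a(0)\}$. Its blocks cover $\cC_{a+a_0}(0)$. Let $\partial Z$ be the set of neighbours of $Z$ which are joined to infinity in $\mathbb G\setminus Z$. Every $z\in\partial Z$ is bad, because $\cC_a(0)$ meets a block adjacent to $Q_z$ but not $Q_z$.

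The cycles of $\mathbb G$ are generated by its unit squares, as one sees by sliding a cycle in direction $e_1$ until its bounding box lies in $\mathbb G$. By \cite[Lemma 2]{Ti}, this implies that $\partial Z$ is connected for sup-norm adjacency. It meets both $\N e_1$ and $\N e_2$, so it lies within distance $2|\partial Z|$ of the origin. For $R$ large, the Peierls argument shows that $|\partial Z|$ has an exponential tail.

Let $z\in Z\cap S_j$ and $i\in\{2,3\}$. Start a path at $z$ which makes the step $-e_1$ when its level is at least $V(z)+\sigma$, and the step $e_i$ otherwise. It goes to infinity inside $\mathbb G\cap\{j\le V<j+3\sigma\}$. Just after its last visit to $Z$, it is at a site of $\partial Z$ which agrees with $z$ outside the coordinates $1$ and $i$. The two sites obtained for $i=2,3$ determine $z_2,\dots,z_d$, and hence $z$. Therefore
\[
|Z\cap S_j|^{1/2}\le|\partial Z\cap\{j\le V<j+3\sigma\}|.
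\]
Summing over $j$ and returning to the original lattice, we find that the sum in the statement is at most $C|\partial Z|$.
\end{proof}

The \emph{height} of a finite graph $A\subset\Z^d$ is $H(A)=\max_AV-\min_AV$, with extrema over sites, and $|A|$ is its number of sites. With $\cC=\cC_{-\infty}(0)$, Lemma~\ref{thin} gives
\begin{equation}\label{crude}
\bP[D(0)\ge t]+\bP[\cC\text{ is finite},\ H(\cC)\ge t\text{ or }|\cC|\ge t^2]\le Ce^{-ct}.
\end{equation}

\begin{lemma}\label{wide}
Let $a\ge-3N$, and let $\mathbb H$ be either the set of edges of level at least $a$, or the set of edges inside $\{V\ge a\}$. With probability at least $1-Ce^{-cN}$ the following holds. If $0$ is joined to $\{\|x\|=N^2\}$ by open edges of $\mathbb H$, then it is joined to $\{V\ge3N\}$ by open edges of $\mathbb H$ inside $\{\|x\|\le N^2\}$.
\end{lemma}

\begin{proof}
By \cite[Lemma 7.78]{Gr}, there are $K$ and $c>0$ such that any two sites of $[0,n]^2\times[0,K]^{d-2}$ are joined in this box with probability at least $c$, for all $n$.

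Let $m\le N^2-10N$ be a positive multiple of $10N$, and reveal the edges which touch $\{\|x\|<m\}$. Suppose that they join $0$ in $\mathbb H$ to a site $z$ with $|z_i|=m$ for some $i\ge2$. Choose $j\notin\{1,i\}$. Consider the box with corner $z+(K+1)e_1$ which has sides $7N$ in the directions $e_1,e_j$, side $K$ in the direction $\operatorname{sign}(z_i)e_i$, and sides $K$ in the other positive directions. This box, and the segment from $z$ to its corner, lie in $\mathbb H$ and in $\{m\le\|x\|<m+10N\}$. With conditional probability at least $cp^{K+1}$ they join $z$ to $\{V\ge3N\}$. There are about $N/10$ successive attempts of this kind.
\end{proof}

An \emph{animal} is a finite connected subgraph $A$ of $\Z^d$. Its weight $w(A)$ is the probability that it is an open cluster. We write $\sum^*$ for sums over animals up to translation. In the proofs we take
\[
\zeta=\sup\Bigl\{\theta:\sum\nolimits^*w(A)e^{\theta H(A)}<\infty\Bigr\}.
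\]
This number is positive by \eqref{crude}, and straight segments show that it is finite. Section~\ref{limit} checks that it is the constant of \cite{FH}.

A site $y$ is a \emph{cut point} of $A$ if $A\cap S_{V(y)}=\{y\}$. Let $\gap(A)$ be the length of the longest open subinterval of $[\min_AV,\max_AV]$ which contains the level of no cut point. The following is \cite[Theorem 1.2]{FH2}, for the height direction $-\ell/|\ell|$.

\begin{theorem}[Fribergh and Hammond]\label{massgap}
For large $k$, among the animals with $k\le H\le k+3\sigma$, those with fewer than $ck$ cut points carry a fraction at most $Ce^{-ck}$ of the total weight.
\end{theorem}

An edge is \emph{behind} $y$ if it has an endpoint in $\{V<V(y)\}$, and \emph{ahead of} $y$ otherwise. We say that $y$ \emph{carries a pocket} if $B(y):=\cC_{V(y)}(y)$ is finite and has $y$ as a cut point. This event depends only on the edges ahead of $y$. When it occurs, $B(y)$ is attached to the rest of its cluster only at $y$. A cut point $y$ of a finite half-space cluster $A$ carries the pocket $A\cap\{V\ge V(y)\}$. By a \emph{pocket} $B$ we mean a possible pocket of the origin, and we put $w_0(B)=\bP[B(0)=B]$.

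A pocket is \emph{terminal} if $0$ is its only cut point. If $B$ is not terminal, let $y$ be the next cut point in order of level. The edges of $B$ behind $y$ form an animal $I$, called a \emph{link}, whose cut points are $0$ and $y$. The rest of $B$ is a translate $y+B'$ of a pocket. Every link can be concatenated with every pocket in this way, and
\begin{equation}\label{product}
w_0(B)=w_1(I)w_0(B'),\qquad H(B)=H(I)+H(B').
\end{equation}
Here $w_1(I)$ is the probability of the required states of those edges touching $I$ which are ahead of $0$ and behind $y$.

\begin{lemma}\label{links}
(i) There is $\delta\in(0,\zeta)$ such that $\sum^*w(A)e^{\theta H(A)+\delta\gap(A)}<\infty$ for all $\theta<\zeta$.

(ii) The weights $w_1(I)e^{\zeta H(I)}$ sum to $1$. Under them, $H(I)$ has a finite mean $\mu_0$ and its renewal sequence satisfies $v_k=1/\mu_0+O(e^{-ck})$. In particular $w_0(H\ge k)\ge ce^{-\zeta k}$ for $k\geq 0$.
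\end{lemma}

\begin{proof}
Let $J(\theta)=\sum_Iw_1(I)e^{\theta H(I)}$, and let $J_0(\theta)$ be the sum of $w_0(B)e^{\theta H(B)}$ over terminal pockets. Since $w_0,w_1\le Cw$, Theorem~\ref{massgap} shows that both are finite at $\zeta+\delta$ for some $\delta\in(0,\zeta)$.

An animal becomes a translate of a pocket when we add the edge $\{x-e_1,x\}$ at a site $x$ of lowest level. This changes the weight by a bounded factor and does not decrease the gap. Hence
\[
\sum_Bw_0(B)e^{\theta H(B)}=J_0(\theta)\sum_{j\ge0}J(\theta)^j
\]
converges for $\theta<\zeta$ and diverges for $\theta>\zeta$. By continuity $J(\zeta)=1$.

The gap of a pocket is the largest height of its links and its terminal piece. So for $\theta<\zeta$,
\[
\sum_Bw_0(B)e^{\theta H(B)+\delta\gap(B)}\le\frac{J(\theta+\delta)J_0(\theta)}{(1-J(\theta))^2}+\frac{J_0(\theta+\delta)}{1-J(\theta)},
\]
which gives (i). The edge $\{0,e_1\}$ is a link, and each path $0,e_1,e_1+e_i,2e_1+e_i$ is a chain of links. Thus the law in (ii) is aperiodic. It has an exponential moment, so its renewal sequence converges exponentially fast. Finally, the chains of links of total height $k$ have weight $e^{-\zeta k}v_k$.
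\end{proof}

\section{Decomposing the walk uniformly in the bias}\label{walk}

We recall some facts on electrical networks, for which we refer to \cite[Chapters 2 and 4]{LP}. Let $\pi(x)$ be the total conductance at $x$. For a finite set $\Lambda$, let $g(x,z)\pi(z)$ be the mean number of visits to $z$ before leaving $\Lambda$, starting from $x$. Then $g$ is symmetric, and $R(x)=g(x,x)$ is the resistance between $x$ and $\Lambda^c$. For $x,z\in\Lambda\cap K_\infty$ we have $g(x,z)\le R(x)$ and
\begin{gather}
R(x)\le|\Lambda|\beta^{-T(x)},\qquad 1/R(x)\le\pi(x)\le2d\beta^{V(x)+\sigma},\label{res}\\
P_x^\omega[\text{hit $z$ before leaving }\Lambda]\le R(x)/R(z).\label{hit}
\end{gather}
The first bound comes from a single path inside $\{V\ge T(x)\}$.

Consider next any finite connected multigraph with oriented edges and conductances $c(e)=e^{bV(e)}$. Let $\Pi$ be the orthogonal projection, on the space of functions of the edges, onto the vectors $\sqrt c\,\nabla\varphi$. The entry $\Pi(e,e')$ is $\sqrt{c(e)/c(e')}$ times the current through $e'$ when a unit current is sent between the ends of $e$. This current has modulus at most $1$ and $\Pi$ is symmetric. Hence
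\begin{equation}\label{decay}
|\Pi(e,e')|\le e^{-b|V(e)-V(e')|/2}.
\end{equation}

Put $\alpha=4d+6$ and $\Lambda_N=\{x:|V(x)|<N,\ \|x\|<N^\alpha\}$.

\begin{proposition}\label{exit}
With $\PR$-probability at least $1-Ce^{-cN}$, the walk leaves $\Lambda_N$ through $\{V\ge N\}$, stays in $\{V>N/2\}$ afterwards, and satisfies $V(X_t)\to\infty$.
\end{proposition}

\begin{proof}
Let $N$ be large and $r=N^2$. We may assume that $D\le N/8$ on $\Lambda_N$, and that the conclusion of Lemma~\ref{wide} holds around every site of $\Lambda_N$ for every $a\in[-3N,3N]\cap\frac12\Z$. These conditions do not involve $b$. We consider only sites and edges of $K_\infty$.

\emph{Step 1: lateral exit when $b\le N$.} Let $\varphi(x)$ be the probability that the walk from $x$ leaves $\Lambda_N$ at a site with $|V|<N$. Let $\mathcal E(m)$ be the sum of $c(e)(\nabla\varphi(e))^2$ over the edges which touch $\Lambda_N$ and lie in $\{\|x\|\le m\}$. We use a hole-filling argument.

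Fix an endpoint $x_e$ of each edge. An edge $e$ inside $\Lambda_N$ is \emph{good} if $x_e$ is joined to $\{|V|\ge N\}$, within lateral distance $r$, by edges of level at least $V(e)$. A connected set of edges which are not good has lateral diameter less than $2r$. Indeed, otherwise Lemma~\ref{wide} would show that its edge of lowest level is good.

Since $\varphi=0$ on $\{|V|\ge N\}$, the Cauchy-Schwarz inequality gives, for a good edge $e=\{x,y\}$ with $\|x_e\|<N^\alpha-2r$,
\begin{equation}\label{good}
c(e)\varphi(x)\varphi(y)\le N^{2d}\sum_{e'}c(e')(\nabla\varphi(e'))^2.
\end{equation}
The sum is over the edges touching $\Lambda_N$ within lateral distance $r$ of $x_e$. There are at most $N^{2d}$ of them.

Let $m+6r<N^\alpha$. Let $U$ consist of $\Lambda_N\cap\{\|x\|\le m+2r\}$ and the sites joined to this set by edges inside $\Lambda_N$ which are not good. Then $U\subset\{\|x\|<m+4r\}$, and all edges from $U$ to $\Lambda_N\setminus U$ are good. As $\varphi$ is harmonic,
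\[
\sum_{x\in U}\varphi(x)\sum_yc(x,y)(\varphi(x)-\varphi(y))=0.
\]
An edge inside $U$, or from $U$ to $\{|V|\ge N\}$, contributes its energy to this sum. Any other edge $\{x,y\}$ contributes at least $-c(x,y)\varphi(x)\varphi(y)$. By \eqref{good},
\[
\mathcal E(m)\le N^{4d}\bigl(\mathcal E(m+6r)-\mathcal E(m)\bigr).
\]
Iterating $\lfloor N^{4d+4}/7\rfloor$ times gives $\mathcal E(r)\le e^{-N^4/8}N^C\beta^{N+\sigma}$. If $\varphi(0)>0$, then by Lemma~\ref{wide} the origin is joined to $\{|V|\ge N\}$ inside $\{\|x\|\le r\}$. So $\varphi(0)^2\le N^{2d}\beta^{N+\sigma}\mathcal E(r)$. For $b\le N$ we obtain $\varphi(0)\le e^{-N}$.

\emph{Step 2: lateral exit when $b>N$.} Identify $\Lambda_N^c$ to one vertex, and choose a spanning tree $\mathfrak t$ of the resulting network with probability proportional to $\exp(b\sum_{e\in\mathfrak t}V(e))$. By Wilson's algorithm, $\varphi(0)$ is the probability of an event for $\mathfrak t$ whose definition does not involve $b$. Its derivative in $b$ is the covariance of this event with $\sum_{e\in\mathfrak t}V(e)$. By the transfer current theorem, $\mathfrak t$ is determinantal with kernel $\Pi$. Distinct levels differ by at least $1/2$, so \eqref{decay} yields
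\[
\Bigl|\frac{d\varphi(0)}{db}\Bigr|^2\le\operatorname{Var}\Bigl(\sum_{e\in\mathfrak t}V(e)\Bigr)=\frac12\sum_{e,e'}(V(e)-V(e'))^2\Pi(e,e')^2\le N^Ce^{-b/2}.
\]
Integrating from $N$ and using Step 1, we get $\varphi(0)\le e^{-N/5}$ for all $b$.

\emph{Step 3: backtracking.} If $x,z\in\Lambda_N$ and $V(z)\le V(x)-N/4$, then \eqref{res} bounds the right side of \eqref{hit} by $N^C\beta^{\sigma-N/8}$. Sum over all such pairs. Outside an event of probability $Ce^{-cN}$, the walk leaves $\Lambda_N$ through $\{V\ge N\}$ and does not backtrack by $N/4$ before doing so. Applying this to all integers $N'\ge N$ proves the proposition.
\end{proof}

A time $t$ is a \emph{record} if $V(X_s)<V(X_t)$ for all $s<t$. A time $t\ge1$ is \emph{fresh} if $t-1$ is a record, $X_t=X_{t-1}+e_1$, and all edges from $X_{t-1}$ to the level $V(X_t)$ are open. Let
\[
\mathcal N=\{V(X_t)\ge V(X_0)\text{ for all }t,\ V(X_t)\to\infty\}.
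\]
The \emph{regeneration times} $\tau_1<\tau_2<\cdots$ are the fresh times at which the shifted walk satisfies $\mathcal N$. The $i$-th \emph{block} is the part of the walk with $\tau_i\le t<\tau_{i+1}$, where $\tau_0=0$. Different blocks visit disjoint sets of levels.

Let $P_*$ be $P$ conditioned on all edges from $-e_1$ to level $0$ being open, and put $\widehat P=P_*[\,\cdot\mid\mathcal N]$.

\begin{proposition}\label{regen}
Almost surely, all $\tau_i$ are finite if $0\in K_\infty$. Seen from $X_{\tau_i}$, $i\geq1$, the future of the walk and the edges touching $\{V\ge V(X_{\tau_i})\}$ have law $\widehat P$ and are independent of the earlier blocks. Moreover
\begin{gather}
\PR[V(X_{\tau_1})\ge N]+\widehat P[V(X_{\tau_1})\ge N]\le Ce^{-cN},\label{regtail}\\
\rho_j:=P[V(X_{\tau_i})=j\text{ for some }i\ge1]=\theta_p/\mu+O(e^{-cj}).\label{regdensity}
\end{gather}
The diameters of the blocks have moments of all orders.
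\end{proposition}

\begin{proof}
Let $t$ be fresh. Among the edges incident to $X_0,\dots,X_{t-1}$, the only ones which touch $\{V\ge V(X_t)\}$ are those required to be open. So, given the past, the edges touching this half-space and the walk until it leaves the half-space are distributed as under $P_*$. The event $\{\tau_i=t\}$ is the intersection of an event of the past with the shift of $\mathcal N$. This gives the renewal property.

We claim that $P_*[\mathcal N]\ge c$. Let $L$ be a large constant and $x=Le_1$, and condition $P_*$ further on the segment from $0$ to $x$ being open. The whole conditioning has probability at least $p^{L+d}$. By Harris' inequality, $\{x\in K_\infty,\ D(x)\le L/2\}$ has conditional probability at least $\theta_p/2$. Apply Proposition~\ref{exit} at $x$ with $N=L^2$. Its error $Ce^{-cL^2}$ is much smaller than $p^{L+d}$. By \eqref{res} and \eqref{hit}, the walk from $x$ visits $\{V<0\}$ before leaving $x+\Lambda_N$ with probability at most $L^C\beta^{\sigma-L/2}$. The walk from $0$ follows the segment with probability at least $(2d)^{-L}$, since the edge in direction $e_1$ has maximal conductance. The claim follows.

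After each record, the next time is fresh with conditional probability at least $p^d/2d$. At a fresh time, regeneration occurs with probability $P_*[\mathcal N]\ge c$. By Proposition~\ref{exit} and \eqref{crude},
\[
P_*[\text{the walk reaches }\{V\ge N\}\text{ before }\{V<0\},\ \mathcal N^c]\le Ce^{-cN}.
\]
So $V(X_{\tau_1})$ is bounded by a geometric sum of variables with uniform exponential tails. As $\widehat P\le C\PR$, we get \eqref{regtail}. With Proposition~\ref{exit}, this also bounds the moments of the diameters.

Under $\widehat P$, the variable $V(X_{\tau_1})$ equals $\sigma$ with probability at least $c$. It equals $\sigma+\ell_i$ with probability at least $c$ whenever $i\ge2$ and $\ell_i>0$. To see this, open the edge from $0$ to $e_i$, close all other edges at $0$ except the one to $-e_1$, and ask that the walk step to $e_i$ and regenerate at time $2$.

The laws on $\N$ which satisfy these lower bounds and the tail bound \eqref{regtail} form a compact family of aperiodic laws. For their generating functions $G$, the function $(1-G(z))/(1-z)$ has no zero in the closed unit disc. By compactness it is uniformly bounded away from $0$ on a larger disc. Cauchy's estimate gives \eqref{regdensity}.
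\end{proof}

\section{Sketch of the proof}\label{sketch}

Put
\[
F(s)=\PR[\tau_2-\tau_1>\beta^s]=\widehat P[\tau_1>\beta^s],
\]
and let $s$ be close to a large integer $h$. A block of duration $\beta^s$ is caused by a single trap of depth about $h$ or more. We cut this trap at a cut point $y$, its \emph{gate}, about $h/4$ levels beyond its top. The time spent beyond $y$ is nearly exponential. Its mean is the product of a resistance, which is nearly determined behind $y$, and of the total conductance of the pocket, which is determined ahead of $y$.

This expresses $F$ as a convolution, and so it expresses $f(b)$ as a product $f_h(b)$ of two factors, up to an error $e^{-ch}$. The approximation $f_h$ involves only $h^C$ edges and $O(h)$ levels. For fixed $h$ we can let $b\to\infty$ in $f_h$, and the uniformity of the error gives Theorem~\ref{qa}(ii).

For part (i), we show that $f_h$ is holomorphic and bounded by $e^{Ch}$ up to distance $c/\log h$ from the real axis. The reason is \eqref{decay}: in a network of $h^C$ edges, levels more than $C\log h$ apart hardly interact. The logarithm is essential. It leads to the series $\sum1/(j\log j)$ in the Denjoy-Carleman criterion, which only just diverges.

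\section{Analysis of the time spent in a pocket}\label{bottom}

For an animal $B$, let $\pi(B)=2\sum_{e\in B}\beta^{V(e)}$.

\begin{lemma}\label{expo}
Suppose that $y$ carries a pocket $B\ne\{y\}$.

(i) The duration $\xi$ of an excursion from $y$ into $B$ satisfies $E\xi\ge2\beta^{H(B)-\sigma}/d$ and $E\xi^2\le2d|B|(E\xi)^2$.

(ii) Let $y\in K_\infty$ and $B\subset\Lambda$, and let $\Theta(y)$ be the number of steps made along edges of $B$ before leaving $\Lambda$. Then
\[
\sup_{t\ge0}\Bigl|P_y^\omega[\Theta(y)>t]-\exp\Bigl(-\frac{t}{R(y)\pi(B)}\Bigr)\Bigr|\le C\Bigl(\frac{|B|}{\beta^{V(y)}R(y)}\Bigr)^{1/3}.
\]
\end{lemma}

\begin{proof}
There are at most $d$ edges of $B$ at $y$. They have conductance $\beta^{V(y)+\sigma/2}$, the smallest in $B$. Let $c_B$ be their total conductance. Then $E\xi=\pi(B)/c_B$. By the commute time identity, the mean hitting time of $y$ from a site of $B$ is at most $d|B|E\xi$. The Markov property now gives (i).

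The time $\Theta(y)$ is a sum of $M$ independent copies of $\xi$, where $M$ is an independent geometric variable on $\{0,1,\dots\}$ with mean $m=c_BR(y)$. By (i),
\[
E\Bigl[\Bigl(\frac{\Theta(y)}{R(y)\pi(B)}-\frac Mm\Bigr)^2\Bigr]\le\frac{2d|B|}m.
\]
The distribution function of $M/m$ is within $C/m$ of the exponential one. Chebyshev's inequality gives (ii).
\end{proof}

With the convention $e^{-t/0}=0$, define
\[
\Phi(s)=\sum_Bw_0(B)\,e^{-\beta^s/\pi(B)}.
\]
For a pocket $B$ with first link $I$, put $\pi'(B)=\pi(B)-\pi(I)$. Put $\pi'(B)=0$ if $B$ is terminal. Let
\[
\psi_B(s)=e^{\zeta s}\bigl(e^{-\beta^s/\pi(B)}-e^{-\beta^s/\pi'(B)}\bigr)\ge0,\qquad\psi=\sum_Bw_0(B)\psi_B.
\]
Finally, let $\mathcal B_h$ be the finite set of pockets with $H(B)\le h$ and $|B|\le h^3$.

\begin{lemma}\label{Phi}
The function $\Psi(s)=\mu_0^{-1}\sum_{j\in\Z}\psi(s+j)$ is continuous and bounded by $C$. There is $c_0>0$ such that, for $s\ge0$ and $h\ge1$,
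\[
c\le e^{\zeta s}\Phi(s)=\Psi(s)+O(e^{-c_0s}),\qquad\sum_{B\notin\mathcal B_h}w_0(B)\int_\R\psi_B\le Ce^{-c_0h}.
\]
\end{lemma}

\begin{proof}
We first show that $\psi(s)\le Ce^{-c|s|}$. Since $\psi(s)\le e^{\zeta s}$, we may take $s$ large. We divide the pockets into four classes, each excluding the previous ones.

Those with $|B|>s^3$ have weight at most $C\exp(-cs^{3/2})$ by \eqref{crude}. Those with $H(B)\le s-\sqrt s$ satisfy $\beta^s/\pi(B)\ge s^2$. Those with $\gap(B)\ge s/2$ have weight at most $e^{-\zeta s-\delta s/2+o(s)}$ by Lemma~\ref{links}. The remaining ones have weight at most $e^{-\zeta s+o(s)}$. Their first link has height less than $s/2$, so $1-\pi'(B)/\pi(B)\le\beta^{-s/4}$ and $\psi_B(s)\le Ce^{\zeta s}\beta^{-s/4}$. This proves the bound on $\psi$, and with it the first assertion.

By \eqref{product},
\[
\Phi(s)=\sum_Iw_1(I)\Phi(s-H(I))+e^{-\zeta s}\psi(s).
\]
Iterating this and using $\Phi\le1$, we get $e^{\zeta s}\Phi(s)=\sum_{k\ge0}v_k\psi(s-k)$. Lemma~\ref{links}(ii) gives the asymptotics. It also gives the lower bound, because $\Phi(s)\ge e^{-1}w_0(H\ge s+\sigma)$.

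For the last estimate, use the bound on $\psi$ when $s>h/2$. When $s\le h/2$, use $\psi_B(s)\le e^{\zeta s}$ and $w_0(\mathcal B_h^c)\le Ce^{-3\zeta h/4}$.
\end{proof}

\section{A deep trap is isolated and has one gate}\label{gates}

Let $h$ be a large integer. We will choose a small $\epsilon>0$ and a large integer $C_1$, both independent of $h$ and $b$. Put
\[
k=\lfloor h/20\rfloor,\qquad n=C_1h,\qquad N=4n,\qquad\Lambda=\{x:|V(x)|<N,\ \|x\|<2N^\alpha\}.
\]
Thus $|\Lambda|\le h^C$. A quantity is \emph{negligible} if it is $O(e^{-(\zeta+c)h})$, and an event is negligible if its probability is.

\begin{lemma}\label{regular}
If $\epsilon$ is small, the following holds outside a negligible set of environments.

(i) For every $x\in\Lambda$ with $D(x)>0$, the cluster of $x$ in $\{V>T(x)\}$ lies in $\{V<T(x)+2h\}$ and within lateral distance $N^2$ of $x$.

(ii) Either $D<(1-\epsilon)h$ on $\Lambda$ (the \emph{shallow} case), or there is a finite half-space cluster $A\subset K_\infty$, with top $T_A$, such that
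\[
\min_AV\le T_A+k,\qquad\max_AV\ge T_A+h/2,\qquad\gap(A)<k,\qquad D\le3k\text{ on }\Lambda\setminus A
\]
(the \emph{deep} case).

The probability of not being in the shallow case is at most $e^{-\zeta(1-4\epsilon)h}$.
\end{lemma}

\begin{proof}
Let $\Lambda^+=[-N^{\alpha+1},N^{\alpha+1}]^d$. Call an animal \emph{sealed} if it meets $\Lambda^+$, it has at most $h^3$ sites, its edges are open, and at most $K$ other edges touching it are open. Apply Lemma~\ref{thin} around every site of $\Lambda^+$, for all $a\in[-2h,-a_0]$, with $t$ a large multiple of $h$. Among $\epsilon h/2$ consecutive terms of the sum in that lemma, one is bounded by a constant. So for a suitable $K=K(\epsilon)$, the following holds outside a negligible event.

\smallskip
$(*)$ If $x\in\Lambda^+$ and $l$ is an integer with $k\le l\le\min(D(x),2h)$, then $\cC_a(x)$ is sealed for some $a$ with $V(x)-l<a\le V(x)-l+\epsilon h$.
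\smallskip

Such a cluster lies in $K_\infty$, so it meets $S_a$. Its height is at least $l-\epsilon h-\sigma$.

A given animal $A$ is sealed with probability at most $h^Cw(A)$. Two disjoint animals $A,A'$ which are not adjacent are both sealed with probability at most $h^Cw(A)w(A')$. Suppose that they are disjoint and adjacent, and join them by one edge to form an animal $A''$. The probability is then at most $h^Cw(A'')$, and each $A''$ comes from at most $h^C$ pairs. Let $u$ be the length of the overlap of the ranges of levels of $A$ and $A'$. No cut point of $A''$ has its level in this overlap. So $\gap(A'')\ge u$ and $H(A'')\ge H(A)+H(A')-u$. For $\theta\ge\delta$ this gives
\[
\theta H(A'')+\delta\gap(A'')\ge\theta H(A)+\delta H(A').
\]

By Lemma~\ref{links}(i), each of the next two events has probability at most $e^{-\zeta(1-3\epsilon)h-\delta k+o(h)}$, which is negligible for small $\epsilon$:
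\begin{itemize}
\item some sealed animal has height at least $(1-3\epsilon)h$ and gap at least $k$;
\item two disjoint sealed animals have heights at least $(1-3\epsilon)h$ and $k$.
\end{itemize}
The existence of a sealed animal of height at least $3h/2$ is also negligible. We exclude these events. We also exclude the failure of Lemma~\ref{wide} around a site of $\Lambda$ for some $a\in[-2h,0]$, which is negligible if $C_1$ is large.

By $(*)$ we now have $D<2h$ on $\Lambda^+$. If the cluster in (i) reached lateral distance $N^2$, then by Lemma~\ref{wide} it would contain a site of $\Lambda^+$ of depth more than $3N$. So it does not, it lies in $\Lambda^+$, and (i) follows.

Suppose that $D(x)\ge(1-\epsilon)h$ for some $x\in\Lambda$. Let $A=\cC_a(x)$ be given by $(*)$ with $l=D(x)$. Then $a\le T_A+\epsilon h$ and $H(A)\ge(1-3\epsilon)h$. This gives the probability bound and the first three properties of $A$.

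Let $z\in\Lambda\setminus A$ with $D(z)>3k$, and let $A'=\cC_{a'}(z)$ be given by $(*)$ with $l=2k$. Since $H(A')\ge k$, it meets $A$. As $z\notin A$, we must have $a'<a$ and $A\subset A'$. Then $T(z)=T_A$, and $D(z)<a'+2k-T_A\le3k$. This is a contradiction.
\end{proof}

For $y\in\Lambda$, let $\mathcal T_y=(\{V\ge V(y)\}\setminus\{y\})\cup\Lambda^c$. An \emph{escape path} is an open path from $y$ to $\mathcal T_y$ made of edges behind $y$, stopped when it reaches $\mathcal T_y$. Let $T^-(y)$ be the largest $a$ for which there is an escape path inside $\{V\ge a\}$. Let $U(y)$ be the cluster of $y$ for the open edges which are behind $y$ and inside $\{V>n\}$. We call $y$ a \emph{gate} if
\[
y\in\Lambda_N,\qquad n+5k\le V(y)\le n+6k,\qquad T^-(y)=n,
\]
and $U(y)$ has no cut point with level in $[n+5k,V(y))$. This event depends on finitely many edges, all behind $y$, and it does not depend on $\beta$. A gate is \emph{active} if it lies in $K_\infty$ and carries a pocket.

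\begin{lemma}\label{onegate}
Assume the conclusions of Lemma~\ref{regular}, in the deep case. If $T_A=n$, let $y_*$ be the first cut point of $A$ with level at least $n+5k$. If $T_A=n$ and $y_*\in\Lambda_N$, then $y_*$ is the only active gate. Otherwise there is no active gate.
\end{lemma}

\begin{proof}
Suppose that $y$ carries a pocket. A simple open path from $y$ which does not stay in $B(y)$ must start with an edge behind $y$. If the path is infinite, or ends in $\{V\ge V(y)\}$, it therefore begins with an escape path. In particular $T(y)\le T^-(y)$ when $y\in K_\infty$.

Let $y$ be an active gate. Then $D(y)\ge5k$, so $y\in A$ and $T_A\le n$. Let $A^+$ be the cluster of $\{V>T_A\}$ which contains $A$. By Lemma~\ref{regular} it lies in $\Lambda$, and it coincides with $A$ on $\{V>T_A+3k\}$.

Suppose that $T_A<n$. Then some escape path lies in $A^+$, and it ends at a site $z\ne y$ of $A\cap S_{V(y)}$. Since $\gap(A)<k$, the sites $y$ and $z$ are joined inside $A\cap\{V\ge V(y)-k\}$. As $z\notin B(y)$, this gives $T^-(y)\ge V(y)-k>n$, which is false.

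So $T_A=n$. No escape path lies in $\{V>n\}$, and hence $A^+=U(y)\cup B(y)$ has $y$ as a cut point. Its earlier cut points are those of $U(y)$. Thus $y=y_*$.

Conversely, let $T_A=n$ and $y_*\in\Lambda_N$. Then $V(y_*)\le n+6k$. As above, $A^+\subset\Lambda$ and $y_*$ is the first cut point of $A^+$ with level at least $n+5k$. So $y_*$ carries a pocket, and none of its escape paths lies in $\{V>n\}$. Together with $T(y_*)\le T^-(y_*)$, this shows that $y_*$ is an active gate.
\end{proof}

\section{The tail of the regeneration times is log-periodic}\label{periodic}

For a gate $y$, let $R^-(y)$ be the resistance between $y$ and $\mathcal T_y$ in the network of open edges behind $y$. Let $q(y)$ be the $P_0^\omega$-probability of hitting $y$ before $\mathcal T_y$. Both depend only on the edges behind $y$.

Some escape path lies in $\{V\ge n\}$, and every escape path uses an edge of level at most $n+\sigma$. Therefore
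\begin{equation}\label{Rminus}
\beta^{-n-\sigma}/(2d|\Lambda|)\le R^-(y)\le|\Lambda|\beta^{-n}.
\end{equation}
So $L(y):=V(y)+\log_\beta R^-(y)$ belongs to $[4k,8k]$. Define the measure
\[
m_h=\sum_y\bE\bigl[\1{y\text{ is a gate}}\,q(y)\,\delta_{L(y)}\bigr].
\]

\begin{proposition}\label{factor}
If $\epsilon$ is small and $C_1$ is large, then uniformly for $s\in[h,h+2]$,
\[
\frac{\theta_p}\mu F(s)=\int\Phi(s-u)\,m_h(du)+O(e^{-(\zeta+c)h}).
\]
The integral is at most $e^{-\zeta(1-5\epsilon)h}$, and $F(s)\ge ch^{-4}e^{-\zeta s}$.
\end{proposition}

\begin{proof}
\emph{Step 1: both sides as expectations.} Define the \emph{location} of a block as $T(x)$, where $x$ is the first site of maximal depth visited by the block. For a block of index $i\ge1$ the location lies in $[V(X_{\tau_i}),V(X_{\tau_{i+1}}))$. It is determined by the block and the edges ahead of $X_{\tau_i}$, because the walk goes to infinity along these edges.

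Let $\chi$ be the number of blocks of index $i\geq1$ with location $n$ and duration more than $\beta^s$. By Proposition~\ref{regen},
\[
E[\chi]=\sum_{j=1}^n\rho_j\,\widehat P[\tau_1>\beta^s,\ \text{the initial block has location }n-j]=\frac{\theta_p}\mu F(s)+O(e^{-cn}).
\]
Next, set
\[
W=\sum_y\1{y\text{ is a gate and carries a pocket}}\,q(y)\exp\Bigl(-\frac{\beta^s}{R^-(y)\pi(B(y))}\Bigr).
\]
The edges behind $y$ and those ahead of $y$ are independent, so $\bE[W]=\int\Phi(s-u)\,m_h(du)$.

Since $\chi\le n$ and $W\le|\Lambda|$, we may discard negligible events when we compare the two expectations. If $0\notin K_\infty$, then $\chi=0$, and $W=0$ unless the cluster of $0$ reaches level $n$. By \eqref{crude} we may therefore assume $0\in K_\infty$. We also assume the conclusions of Lemma~\ref{regular}.

Let $\mathcal G$ be the event that the walk leaves $\Lambda_N$ through $\{V\ge N\}$ and regenerates at some level in $[1,n]$ and at some level in $(2n,N)$. Its complement is negligible under $\PR$ by Section~\ref{walk}. On $\mathcal G$, the blocks which start at a level at most $2n$ end before the walk leaves $\Lambda_N$.

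\emph{Step 2: the shallow case.} By \eqref{res}, the mean exit time of $\Lambda$ from any site of $K_\infty$ is at most
\[
\sum_{x\in\Lambda\cap K_\infty}\pi(x)R(x)\le\beta^{(1-\epsilon/2)h}.
\]
By the Markov property, $P_0^\omega[\chi>0,\mathcal G]\le C\exp(-c\beta^{\epsilon h/2})$. The pocket of an active gate $y$ lies in $\Lambda$ by Lemma~\ref{regular}(i), and $T(y)\le n$. So \eqref{Rminus} gives $R^-(y)\pi(B(y))\le\beta^{(1-\epsilon/2)h}$. Both contributions are negligible. With Lemma~\ref{regular}, this also proves the upper bound on $\bE[W]$.

\emph{Step 3: the deep case.} Let $\Theta_0$ be the time spent at sites of depth at most $6k$ before leaving $\Lambda$. By \eqref{res} its mean is at most $\beta^{7k}$. Hence $P_0^\omega[\Theta_0>\beta^{s-k}]\le\beta^{-k}$.

Let $\Theta=\Theta(y_*)$ if there is an active gate, and $\Theta=0$ otherwise. On $\mathcal G\cap\{\Theta_0\le\beta^{s-k}\}$ we claim that
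\begin{equation}\label{sandwich}
\1{\Theta>\beta^s}\le\chi\le\1{\Theta>\beta^s-\beta^{s-k}}.
\end{equation}
All visits to $y_*$, and so all excursions into its pocket, belong to one block. The deepest sites of this block have depth at least $5k$. They lie in $A$, so the block has location $n$. This gives the first inequality.

Conversely, a block counted by $\chi$ visits a site of depth more than $6k$. So its deepest sites lie in $A$, and $T_A=n$. All its sites of depth more than $6k$ lie in $B(y_*)\setminus\{y_*\}$. It is therefore the block which visits $y_*$, we have $y_*\in\Lambda_N$, and its duration is at most $\Theta+\Theta_0$. This proves \eqref{sandwich}.

If there is no active gate, then $\Theta=W=0$. Otherwise write $y=y_*$. Every $z\in S_{V(y)}\cap\Lambda\cap K_\infty$ other than $y$ lies outside $A$, so $T(z)\ge n+2k$. By \eqref{res} and \eqref{Rminus},
\[
R(z)\le\beta^{-k}R^-(y).
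\]
The pocket is a dead end, so $R^-(y)$ is also the resistance between $y$ and $\mathcal T_y\setminus B(y)$ in the whole network. A walk from $y$ or from $0$ enters this last set either outside $\Lambda$ or at one of the sites $z$. The Markov property, the bound $g(z,y)\le R(z)$ and \eqref{hit} give
\begin{gather*}
R^-(y)\le R(y)\le(1+\beta^{-k})R^-(y),\\
0\le P_0^\omega[\text{hit $y$ before leaving }\Lambda]-q(y)\le\beta^{-k}.
\end{gather*}
Since $\beta^{V(y)}R(y)\ge\beta^{4k}$, Lemma~\ref{expo}(ii) now shows that
\[
P_0^\omega[\Theta>t]=q(y)\exp\Bigl(-\frac t{R^-(y)\pi(B(y))}\Bigr)+O(\beta^{-k})
\]
uniformly in $t\geq0$. By \eqref{sandwich}, $|E_0^\omega[\chi]-W|\le Cn(\beta^{-k}+P_0^\omega[\mathcal G^c])$. The deep case has probability at most $e^{-\zeta(1-4\epsilon)h}$. So the total error is negligible if $4\zeta\epsilon<b_0/40$.

\emph{Step 4: the lower bound.} Under $P$, the edges ahead of $X_{\Delta_n}$ are independent of the past. By Lemma~\ref{links}(ii) and \eqref{crude}, with probability at least $ce^{-\zeta s}$ this site exists and carries a pocket with $|B|\le h^3$ and $H(B)>s+\sigma+b_0^{-1}\log d$. The walk steps into the pocket with probability at least $1/2d$. By Lemma~\ref{expo}(i) and the Paley-Zygmund inequality, the excursion lasts more than $\beta^s$ with probability at least $ch^{-3}$. On $\mathcal G$, it belongs to a block of index between $1$ and $2n$. Hence $2nF(s)\ge ch^{-3}e^{-\zeta s}$, up to a negligible error.
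\end{proof}

\begin{proposition}\label{approx}
There is a continuous function $\kappa_\beta\ge c$ of period $1$ which satisfies \eqref{taileq}. For $\eta\in\{\zeta,\zeta+4\pi i\}$,
\[
\frac{\theta_p}\mu\int_0^1\kappa_\beta(s)e^{(\eta-\zeta)s}\,ds=f_h^\eta(b)+O(e^{-ch}),
\]
where, with the convention $0^{\eta/b}=0$,
\begin{equation}\label{fh}
\begin{split}
f_h^\eta(b)={}&\frac{\Gamma(\eta/b)}{\mu_0b}\sum_{B\in\mathcal B_h}w_0(B)\bigl(\pi(B)^{\eta/b}-\pi'(B)^{\eta/b}\bigr)\\
&\times\sum_y\bE\bigl[\1{y\text{ is a gate}}\,q(y)\,e^{\eta V(y)}R^-(y)^{\eta/b}\bigr].
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Choose $\epsilon$ so that also $5\zeta\epsilon<c_0/4$. The lower bound on $\Phi$ and the upper bound in Proposition~\ref{factor} give
\[
\int e^{\zeta u}m_h(du)\le Ce^{c_0h/4}.
\]
Let $\Psi_h(s)=\int\Psi(s-u)e^{\zeta u}m_h(du)$. This function is continuous and has period $1$. Since $m_h$ is carried by $[0,h/2]$, Lemma~\ref{Phi} and Proposition~\ref{factor} yield
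\[
\frac{\theta_p}\mu e^{\zeta s}F(s)=\Psi_h(s)+O(e^{-ch}),\qquad s\in[h,h+2].
\]
Comparing $h$ and $h+1$ on $[h+1,h+2]$, we get $\sup|\Psi_{h+1}-\Psi_h|\le Ce^{-ch}$. So $\Psi_h$ converges uniformly and exponentially fast. We call its limit $(\theta_p/\mu)\kappa_\beta$, and \eqref{taileq} follows.

By \eqref{regtail} we have $1\le\mu\le C$. The lower bound on $F$ therefore gives $\kappa_\beta\ge ch^{-4}-Ce^{-ch}$ for every large $h$. Hence $\kappa_\beta\ge c$.

Finally,
\[
\int_0^1\Psi_h(s)e^{(\eta-\zeta)s}ds=\frac1{\mu_0}\int_\R\psi(s)e^{(\eta-\zeta)s}ds\int e^{\eta u}m_h(du).
\]
By Lemma~\ref{Phi}, restricting the sum which defines $\psi$ to $\mathcal B_h$ changes this by $O(e^{-ch})$. The identity $\int_\R e^{\eta s}e^{-\beta^s/x}ds=b^{-1}\Gamma(\eta/b)x^{\eta/b}$ then gives \eqref{fh}.
\end{proof}

\section{Electrical networks with a complex bias}\label{complex}

The next lemma does not involve percolation. Consider a connected multigraph with at most $m$ edges, $m\ge3$, and with a distinguished vertex $\partial$. Each edge has a level $V(e)\in[-M,M]$. For $z\in\mathbb C$, let $\mathcal L_z$ be the Laplacian with conductances $e^{zV(e)}$, acting on functions which vanish at $\partial$.

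\begin{lemma}\label{network}
Let $b>0$ and $r=b/(16\log m)$. For $|z-b|\le r$ the matrix $\mathcal L_z$ is invertible, and its inverse satisfies $|g_z(x,y)|\le2me^{2bM}$. For $y\ne\partial$, the function $g_z(y,y)$ has a holomorphic logarithm in this disc, and
\[
|\log g_z(y,y)|\le C(bM+\log m)\qquad\text{for }|z-b|\le r/2,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of Section~\ref{walk} for the real parameter $b$. View $V$ as a diagonal matrix and put $\Pi(u)=e^{uV}\Pi e^{-uV}$ for $u\in\mathbb C$. In this proof $\|\cdot\|$ is the operator norm.

If $\operatorname{Re}u=0$, then $\|\Pi(u)\|\le1$. If $|\operatorname{Re}u|\le b/2$, all entries of $\Pi(u)$ have modulus at most $1$ by \eqref{decay}, so $\|\Pi(u)\|\le m$. The three lines theorem gives
\[
\|\Pi(u)\|\le m^{2|\operatorname{Re}u|/b}\le e\qquad\text{for }|u|\le8r.
\]
By the Schwarz lemma, $\|\Pi(u)-\Pi\|\le1/2$ for $|u|\le r$.

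The map $\varphi\mapsto e^{bV/2}\nabla\varphi$ can be written $O\mathcal L_b^{1/2}$, where $O$ is a real isometry with $OO^{\top}=\Pi$. With $A_u=O^\top e^{uV}O$ we have
\[
\mathcal L_{b+u}=\mathcal L_b^{1/2}A_u\mathcal L_b^{1/2},\qquad A_uA_{-u}=I+O^\top(\Pi(u)-\Pi)O.
\]
So for $|u|\le r$ the matrix $A_u$ is invertible, and $\|A_u^{-1}\|\le2\|A_{-u}\|\le2e^{bM}$. Hence
\[
|g_{b+u}(x,y)|\le2e^{bM}\sqrt{g_b(x,x)g_b(y,y)}.
\]
The first assertion follows, because $m^{-1}e^{-bM}\le g_b(x,x)\le me^{bM}$.

By Cramer's rule, $g_z(y,y)=\det\mathcal L_z'/\det\mathcal L_z$, where $\mathcal L'_z$ belongs to the graph in which $y$ is identified with $\partial$. The first assertion applies to that graph too, so $g_z(y,y)\ne0$. We have bounded the real part of $\log g_z(y,y)$ from above, and its modulus at $z=b$. The Borel-Carath\'eodory inequality completes the proof.
\end{proof}

\begin{proposition}\label{holo}
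Let $I\subset(b_0,\infty)$ be a compact interval. There are $c,C$ such that, for all $b\in I$ and all large $h$, the function $f_h^\eta$ extends holomorphically to $\{|z-b|\le c/\log h\}$ and is bounded there by $e^{Ch}$.
\end{proposition}

\begin{proof}
The set $\mathcal B_h$, the weights $w_0$, the number $\mu_0$ and the gate events do not depend on $b$. The expectations in \eqref{fh} are finite sums. So it is enough to continue each factor with a bound $e^{Ch}$.

For a gate $y$, take the open edges behind $y$ which touch $\Lambda$. Identify $\mathcal T_y$ to a vertex $\partial$, and keep the component of $\partial$, which contains $y$. This graph has at most $h^C$ edges, and its levels are $O(h)$. We have $R^-(y)=g_b(y,y)$. We also have $q(y)=g_b(0,y)/g_b(y,y)$, or $q(y)=0$ for all $b$ if the origin is not in the component. Lemma~\ref{network} gives the required continuation of $q(y)$ and of $R^-(y)^{\eta/b}=\exp(\eta b^{-1}\log R^-(y))$.

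For $\pi(B)$ and $\pi'(B)$, when they are not zero, apply the lemma to the graph in which the relevant edges join two vertices in parallel. Its Green function is $2/\pi(B)$ or $2/\pi'(B)$. The factor $\Gamma(\eta/z)/z$ is holomorphic and bounded near $I$.
\end{proof}

\section{Proofs of the theorems}\label{limit}

\subsection{Proof of Theorem \ref{qa}}

Let $\eta=\zeta+4\pi i$. For (i), fix a compact interval $I\subset(0,\infty)$ and take $b_0<\min I$. Let $b\in I$ and $d_h=f_{h+1}^\eta-f_h^\eta$.

By Proposition~\ref{holo}, $|d_h|\le e^{Ch}$ on the disc of radius $c/\log h$ around $b$. By Proposition~\ref{approx}, $|d_h|\le Ce^{-ch}$ on the real diameter of this disc. In each of the two half-discs, the harmonic measure of the diameter tends to $1$ at the centre. The two-constants theorem therefore gives $c'>0$ such that
\[
|d_h(z)|\le Ce^{-c'h}\qquad\text{for }|z-b|\le c'/\log h.
\]
By Cauchy's estimate, $|d_h^{(j)}(b)|\le Cj!\,(\log h/c')^je^{-c'h}$.

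Let $K=\max(3,2/c')$. Since $\log h\le\log(Kj)+h/(Kj)$, we have $(\log h)^j\le(\log(Kj))^je^{c'h/2}$ for $j\geq1$. So the series $f=f_{h_0}^\eta+\sum_{h\ge h_0}d_h$ can be differentiated term by term, and summing the bounds proves (i).

For (ii), take $b_0=1$, fix a large $h$ and let $b\to\infty$. The quantities $\pi(B)$, $\pi'(B)$ and $R^-(y)$ in \eqref{fh} range over finitely many rational functions of $\beta^{1/2}$. If $x$ is one of them and $x\ne0$, then $\log_\beta x$ converges to an element of $\frac12\Z$. Hence $x^{\zeta/b}$ stays bounded and $x^{\eta/b}-x^{\zeta/b}\to0$. Also $0\le q(y)\le1$, $\Gamma(\eta/b)/b\to1/\eta$ and $\Gamma(\zeta/b)/b\to1/\zeta$. Therefore
\[
f_h^\eta(b)-\frac\zeta\eta f_h^\zeta(b)\to0.
\]
The error in Proposition~\ref{approx} is uniform in $b\ge1$, and $\mu\le C$. It follows that
\[
\limsup_{\beta\to\infty}\Bigl|\int_0^1\kappa_\beta(s)e^{4\pi is}ds-\frac\zeta\eta\int_0^1\kappa_\beta(s)ds\Bigr|\le Ce^{-ch}.
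\]
Let $h\to\infty$ and recall that $\kappa_\beta\ge c$. This proves (ii). \qed

\subsection{Proof of Theorem \ref{tail}}

The asymptotics \eqref{taileq} hold by Proposition~\ref{approx}, as $b_0$ is arbitrary. If $\kappa_\beta$ is constant, then $f(b)=0$. By Theorem~\ref{qa}(ii), $f(b)\ne0$ for large $b$.

Suppose that the zeros of $f$ accumulate at some $b_*\in(0,\infty)$. Then all derivatives of $f$ vanish at $b_*$. Since $\sum1/(j\log j)=\infty$, the Denjoy-Carleman theorem \cite[Theorem 1.3.8]{Ho} says that a function with the bounds of Theorem~\ref{qa}(i) which vanishes to infinite order at a point is identically zero. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\mathcal X$ be the set of $\beta$ with $\gamma<2$ for which $\kappa=\kappa_\beta$ is constant. It is finite by Theorem~\ref{tail}. Fix $\beta\notin\mathcal X$ with $\gamma<2$. The variables $\xi_i=\tau_{i+1}-\tau_i$, $i\ge1$, are i.i.d. Put $\mathbf m=\ES[X_{\tau_2}-X_{\tau_1}]$, so that $V(\mathbf m)=\mu>0$.

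Say that $t\to\infty$ \emph{with phase} $\phi$ if $\log_\beta t\to\phi$ modulo $1$. In that case \eqref{taileq} gives
\[
t^\gamma\,\PR[\xi_1>xt]\to\nu_\phi(x,\infty):=x^{-\gamma}\kappa(\phi+\log_\beta x),\qquad x>0.
\]
The bound $\PR[\xi_1>t]\le Ct^{-\gamma}$ controls the truncated moments. By the limit theorem for triangular arrays \cite[Chapters 15 and 16]{Ka},
\begin{equation}\label{levy}
\Bigl(\frac{\tau_{\lfloor ut^\gamma\rfloor}-uc_t}t\Bigr)_{u\ge0}\xrightarrow{d}\mathcal S_\phi
\end{equation}
in the Skorokhod topology. Here $\mathcal S_\phi$ is a L\'evy process with L\'evy measure $\nu_\phi$ and no Gaussian part. We take $c_t=0$ if $\gamma<1$, $c_t=t\,\ES[\xi_1\wedge t]$ if $\gamma=1$, and $c_t=t^\gamma\ES[\xi_1]$ if $\gamma>1$. For $\gamma<1$ the limit is a strictly increasing subordinator without drift.

We use \eqref{levy} with $t=n$ or $t=n^{1/\gamma}$. Every phase is then attained along a subsequence, and every subsequence has a further subsequence with a phase. So the tightness in (ii) and (iii) follows from the convergences below.

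(i) The index of the block which contains $\Delta_n$ is $n/\mu+O(\sqrt n)$ in probability. For small $\epsilon>0$, the total duration of $n^{1/2+\epsilon}$ given blocks is $o(n^{1/\gamma})$ in probability. Hence, if $t=n^{1/\gamma}$ has phase $\phi$,
\[
(\Delta_n-c_t/\mu)/t\xrightarrow{d}\mathcal S_\phi(1/\mu).
\]
For large $\beta$ this can be compared with the result $\Delta_n=n^{1/\gamma+o(1)}$ of \cite{FH}. It shows that the constant $\zeta$ of Section~\ref{trap} is the one in the introduction.

Suppose that some affine normalization of $\Delta_n$ has a non-degenerate limit. By the convergence of types theorem, all the laws of $\mathcal S_\phi(1/\mu)$ are of the same type. Comparing L\'evy measures, for each $\phi$ there is $a>0$ with
\[
\kappa(\phi+s)=a^\gamma\kappa(s-\log_\beta a)\qquad\text{for all }s.
\]
Integrating over a period gives $a=1$. So $\kappa$ is constant, which is a contradiction.

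(ii) Let $\gamma<1$, and let $n\to\infty$ with phase $\phi$. The inverse $\mathcal S_\phi^{-1}$ is continuous. By \eqref{levy}, the number of blocks completed at time $n$, divided by $n^\gamma$, converges in law to $\mathcal S_\phi^{-1}(1)$. The law of large numbers and the moment bound on the diameters give
\[
X_n/n^\gamma\xrightarrow{d}\mathcal S_\phi^{-1}(1)\,\mathbf m.
\]
The process $(\mathcal S_0(x^\gamma u)/x)_{u\ge0}$ has the law of $\mathcal S_{\log_\beta x}$. Therefore
\[
E[\mathcal S_0^{-1}(x)]=x^\gamma E[\mathcal S_{\log_\beta x}^{-1}(1)].
\]
If $X_n/n^\gamma$ converged in law, the right side would be a constant multiple of $x^\gamma$. The Laplace-Stieltjes transform of the left side is the reciprocal of the Laplace exponent of $\mathcal S_0$. So $\mathcal S_0$ would be stable and $\kappa$ would be constant.

(iii) Let $1<\gamma<2$. Then $v=\mathbf m/\ES[\xi_1]$, and
\[
X_{\tau_i}-\tau_iv=(X_{\tau_i}-i\mathbf m)-(\tau_i-i\ES[\xi_1])v.
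\]
Take for $i$ the index of the block which contains $n$. Then $i/n\to1/\ES[\xi_1]$, and $n-\tau_i$ is tight because $\xi_1$ has a finite mean. The first term on the right is $O(\sqrt n)$ in probability. If $n^{1/\gamma}$ has phase $\phi$, then \eqref{levy} gives
\[
(X_n-nv)/n^{1/\gamma}\xrightarrow{d}-\mathcal S_\phi(1/\ES[\xi_1])\,v.
\]
Since $\kappa$ is not constant, the L\'evy measures $\nu_\phi$ are not all equal. So these limit laws are not all equal. \qed

\end{document}
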